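\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\vol{\mathrm{vol}\,}
\def\h{\widehat{h}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\NR{N^{1}(X)_{\R}}
\def\pf{\noindent\emph{Proof:} }
\def\done{\hfill$\Box$\medskip}

\begin{document}

\title{Okounkov regions for higher cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Okounkov's construction from global sections to cohomology in every degree. On any projective variety in characteristic zero, a flag cut out by ample divisors assigns to each real divisor class a collection of bounded open sets in Euclidean space, whose volumes are the asymptotic cohomological functions of the class. As applications, we write the self-intersection number of any divisor as an alternating sum of volumes, and we extend restricted volumes and the formula for the derivative of the volume to higher cohomology.
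\end{abstract}

\section{Introduction}

Let $L$ be a line bundle on a projective variety $X$ of dimension $n$. When $L$ is big, the sections of its multiples can be counted by convex geometry. Following Okounkov \cite{Ok}, Lazarsfeld and Musta\c{t}\u{a} \cite{LM} and Kaveh and Khovanskii \cite{KK} attach to $L$ a convex body in $\R^n$ whose volume gives the growth rate of $h^0(mL)$. For a general $L$, however, the higher cohomology groups can grow just as fast, and there may be no sections at all. This growth is measured by the asymptotic cohomological functions
\[
\h^i(L)=\limsup_m \frac{h^i(X,mL)}{m^n/n!},
\]
which K\"uronya extended to continuous functions on $\NR$ \cite{Kur}.

On toric varieties, Hering, K\"uronya, and Payne found a picture that covers all degrees \cite{HKP}. A toric divisor determines a hyperplane arrangement, one of whose regions is the usual polytope. Each $\h^i$, and hence the self-intersection number, is a combination of the volumes of the bounded regions. For arbitrary varieties, Okounkov bodies reproduce this picture in degree $0$ and, by duality, in degree $n$. In the intermediate degrees there are upper bounds, such as Demailly's Morse inequalities (see \cite{Dem}) and Cadorel's algebraic versions of them \cite{Cad}, but we know of no earlier formula by Euclidean volumes. Even the convergence of $h^i(mL)/m^n$ is left open in \cite{HKP}, and it appears as a hypothesis in \cite{Li}. In this paper we construct regions in all degrees, on every projective variety in characteristic zero.

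Let $X$ be an integral projective scheme of dimension $n\geq1$ over an algebraically closed field $k$ of characteristic zero. An \emph{ample flag} consists of ample effective Cartier divisors $A_1,\ldots,A_{n-1}$ such that each $Y_j=A_1\cap\cdots\cap A_j$ is integral of codimension $j$, together with a smooth point $y$ of the curve $Y_{n-1}$. We put $Y_0=X$. Ample flags exist by Bertini's theorem, and we fix one. Write
\[
I_i=\Z_{<0}^{\,i}\times\Z_{\geq0}^{\,n-i},\qquad O_i=\R_{<0}^{\,i}\times\R_{>0}^{\,n-i}.
\]
For $i<n$, a class in $H^i(X,L)$ can be represented by a polar part along $Y_i$, which has a Laurent expansion at $y$. In Section 2 we take leading terms of these expansions and obtain a set $\Gamma^i(L)\subset I_i$ with exactly $h^i(X,L)$ elements. The set $\Gamma^0(L)$ is Okounkov's set of valuation vectors, and $\Gamma^n(L)$ is defined by duality.

\begin{definition}\label{region}
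The $i$-th \emph{Okounkov region} $\Delta^i\subset\NR\times\R^n$ is the set of points having a neighborhood $U$ with the following property: for all $m\gg0$, if $L$ is a line bundle, $v\in\Z^n$, and $([L],v)\in mU$, then $v\in\Gamma^i(L)$. The fiber of $\Delta^i$ over $\xi\in\NR$ is denoted $\Delta^i(\xi)$.
\end{definition}

\noindent In any $\R^d$ we write $\mathrm{vol}$ for $d!$ times Lebesgue measure.

\begin{theorem}[Volume formula]\label{main}
For every $\xi\in\NR$ and $0\leq i\leq n$, the region $\Delta^i(\xi)$ is a bounded open subset of $O_i$ whose boundary has measure zero. If $L_m$ are line bundles with $[L_m]/m\to\xi$, then $\Gamma^i(L_m)$ and $m\Delta^i(\xi)\cap\Z^n$ differ in $o(m^n)$ points. In particular,
\[
\h^i(\xi)=\lim_m\frac{h^i(X,L_m)}{m^n/n!}=\vol\Delta^i(\xi).
\]
\end{theorem}

\noindent No positivity is assumed of $\xi$. Asymptotic Riemann--Roch now gives the counterpart, on an arbitrary variety, of \cite[Theorem 1]{HKP}.

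\begin{corollary}[Self-intersection formula]
For every $\xi\in\NR$,
\[
(\xi^n)=\sum_{i=0}^n(-1)^i\,\vol\Delta^i(\xi).
\]
\end{corollary}

The regions need not be convex, even on surfaces. Each one lies between two Lipschitz walls, which take the place of the hyperplanes of the toric arrangement.

\begin{theorem}[Shape of the regions]\label{shape}
For $0\leq i<n$ there are functions $\alpha_i\leq\beta_i$ on $\NR\times\overline{O}_i$ such that
\[
\Delta^i=\{x\in\NR\times O_i:\ \alpha_i(x)<0<\beta_i(x)\}.
\]
Apart from $\beta_0=+\infty$, they are Lipschitz and positively homogeneous of degree one. The cone $\Delta^0$ is convex, its fiber over a big divisor is the interior of the Okounkov body, and $\Delta^n=-\Delta^0$. For every $i$, if $x',x''\in\Delta^0$ and both $x$ and $x+x'+x''$ lie in $\Delta^i$, then so does $x+x'$.
\end{theorem}

Slices of Okounkov bodies compute the restricted volumes of \cite{ELMNP}, and these give the derivative of the volume function \cite{BFJ,LM}. Our last theorem extends both facts to higher cohomology. Let $r^q_j(L)$ be the rank of the restriction map $H^q(X,L)\to H^q(Y_j,L)$.

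\begin{theorem}[Higher restricted volumes]\label{restricted}
Suppose that $n\geq2$ and that $X$ and the $Y_j$ are smooth. There is a set $\Sigma=-\Sigma\subset\NR$, meeting every line of ample direction in a countable set, such that the following holds for $\xi\notin\Sigma$. If $0<j<n$, $0\leq q\leq n-j$, and $[L_m]/m\to\xi$, then
\[
\mathrm{vol}^q_{X|Y_j}(\xi):=\lim_m\frac{r^q_j(L_m)}{m^{n-j}/(n-j)!}
\]
exists and is the $(n-j)$-dimensional volume of $\overline{\Delta^{n-q}(-\xi)}\cap\{u_1=\cdots=u_j=0\}$. Moreover, with $\mathrm{vol}^n_{X|Y_1}=0$, for $0\leq q\leq n$ we have
\[
\frac{d}{dt}\Big|_{t=0}\h^q(\xi+tA_1)=n\left(\mathrm{vol}^q_{X|Y_1}(\xi)-\mathrm{vol}^{n-q}_{X|Y_1}(-\xi)\right).
\]
\end{theorem}

\noindent Examples in Section 5 show that the exceptional set cannot be dropped. They also show that Theorem \ref{main} fails in positive characteristic, even when the normalized dimensions converge.

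The theory in degree zero rests on the fact that the sets $\Gamma^0(mL)$ form a semigroup. This is lost in higher degree, and we use two other tools. The first is differentiation of sections at the cost of a fixed twist, in the spirit of \cite{EKL}. It lets us detect leading exponents from the dimensions of spaces of sections of a few sheaves. The second is reduction modulo many primes, used by Totaro, building on Arapura, to prove partial vanishing theorems \cite{Ara,Tot}. We make it quantitative by comparing $F_*\OO_X$ with a sum of line bundles, as in Hilbert--Kunz theory \cite{Mon}; this is done in an appendix. Nonconvex relatives of Okounkov bodies also occur in the work of Hern\'andez and Jeffries on local rings of a fixed prime characteristic \cite{HJ}.

\section{Exponents of cohomology classes}

The characteristic plays no role in this section. We write line bundles additively, put $\cF(L)=\cF\otimes L$, and fix a norm on $\NR$ and a very ample effective divisor $H$ that misses $y$. Given a coherent sheaf $\cF$ and an ample divisor $A$, there is a constant $c$ such that the following hold for all $L$ and all $N\geq c(\|L\|+1)$.
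\begin{itemize}
\item[(F1)] $\cF(L+NA+P)$ has no higher cohomology, for any nef $P$.
\item[(F2)] $L+NH$ is globally generated.
\item[(F3)] $h^j(\cF(L))\leq c(\|L\|+1)^{\dim\mathrm{Supp}\,\cF}$ for all $j$.
\end{itemize}
The first is a consequence of Fujita's vanishing theorem \cite[1.4.35]{PAG}, and the second follows by Castelnuovo--Mumford regularity. The third follows by induction on the dimension, comparing $L$ with $L+NH$ one hyperplane section at a time.

Fix $0\leq i<n$. Put $S=A_1+\cdots+A_i$, and write $aA=\sum a_jA_j$ for $a\in\Z^i$. The sheaf of \emph{polar parts} along $Y_i$ is
\[
\cP=\OO(*S)\Big/\sum_{j\leq i}\OO(*(S-A_j)),
\]
where $*$ allows poles of any order. This is the local cohomology sheaf $\mathcal{H}^i_{Y_i}(\OO_X)$, and for $i=0$ it is $\OO_X$. A \emph{staircase} is a finite subset $T\subset\Z^i_{>0}$ that is closed downward for the componentwise order. Let $\cP_T\subset\cP$ be the sum of the images of $\OO(aA)$ for $a\in T$, and let $\cP_N$ be the image of $\OO(NS)$. The equations of $A_1,\ldots,A_i$ form a regular sequence at each point of $Y_i$. Therefore
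\begin{equation}\label{graded}
\cP_T/\cP_{T\smallsetminus\{a\}}\cong\OO_{Y_i}(aA)\quad\mbox{if $a$ is maximal in $T$},
\end{equation}
and for $i>0$ there are Koszul resolutions, compatible as $N$ increases,
\begin{equation}\label{koszul}
0\to\OO\to\bigoplus_{j\leq i}\OO(NA_j)\to\cdots\to\OO(NS)\to\cP_N\to0.
\end{equation}
Set
\[
Z_N(L)=H^0(X,\cP_N(L)),\qquad B_N(L)=\mathrm{im}\big(H^0(X,L+NS)\to Z_N(L)\big),
\]
except that $B_N(L)=0$ when $i=0$. Let $Z(L)$ and $B(L)$ be the unions over $N$. The letter $V$ will stand for either $Z$ or $B$.

Choose regular parameters $t_1,\ldots,t_n$ at $y$ such that $t_j$ is an equation of $A_j$ for $j<n$, and trivialize $L$ at $y$. Each $\eta\in Z(L)$ has an expansion $\sum_{u\in I_i}c_ut^u$ with poles of bounded order. The \emph{exponents} of $\eta$ are the $u$ with $c_u\neq0$. By (\ref{graded}), the sheaves $\cP_N$ and $\cP_N/\cP_T$ are filtered by line bundles on the integral scheme $Y_i$. Hence $\eta$ is determined by its expansion, and $\eta$ is a section of $\cP_T(L)$ exactly when $-(u_1,\ldots,u_i)\in T$ for all of its exponents.

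For $\eta\neq0$, let $\nu(\eta)$ be the lexicographically smallest exponent. If $\nu(\eta)=(-a,w)$, then $a$ is maximal in the smallest staircase supporting $\eta$. The coefficient of $t^{-a}$ is then a section of $(L+aA)|_{Y_i}$, and $w$ is its valuation vector for the flag $Y_i\supset\cdots\supset Y_{n-1}\ni y$. So $\nu$ depends only on the flag. For a subspace $W$ we write $\nu(W)$ for the set of values on nonzero elements. By row reduction, $\#\nu(W)=\dim W$ when $W$ is finite dimensional.

\begin{definition}
For $i<n$, let $\Gamma^i(L)=\nu(Z(L))\smallsetminus\nu(B(L))$. Let
\[
\Gamma^n(L)=-(1,\ldots,1)-\nu\big(H^0(X,\omega_X(-L))\big),
\]
where $\omega_X$ is the dualizing sheaf and $\nu$ is the smallest exponent in the Taylor expansion at $y$.
\end{definition}

\noindent Let $\Box_N$ be the set of $u\in I_i$ whose coordinates are all at least $-N$.

\begin{lemma}\label{truncation}
There is a constant $C$ such that, for all $L$ and all $N\geq C(\|L\|+1)$:
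\begin{enumerate}
\item[(i)] $Z_N(L)/B_N(L)\cong Z(L)/B(L)\cong H^i(X,L)$;
\item[(ii)] $\nu(V_N(L))=\nu(V(L))\cap\Box_N$, and $\Gamma^i(L)\subset\Box_N$;
\item[(iii)] all coordinates of the points of $\nu(Z_N(L))$ are less than $CN$.
\end{enumerate}
\end{lemma}

\pf Parts (i) and (ii) are trivial for $i=0$, so let $i>0$. Twist (\ref{koszul}) by $L$. By (F1), the terms other than $L$ and $\cP_N(L)$ have no higher cohomology. This gives isomorphisms $Z_N/B_N\cong H^i(X,L)$, compatible as $N$ increases, and proves (i). In particular $B\cap Z_N=B_N$.

For (ii), let $\eta\in Z(L)$ be nonzero, with smallest supporting staircase $T$. Suppose that $a\in T$ is maximal and that some $a_j>N$. By (F1) for the ideal sheaf of $Y_i$, the coefficient of $t^{-a}$ extends to a section of $L+aA$ on $X$. The polar part $\eta_a\in B(L)$ of this section has the same coefficient of $t^{-a}$ as $\eta$. It involves only those $t^{-a'}$ with $a'\leq a$ componentwise.

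If $\nu(\eta)\notin\Box_N$, take $a$ from the first $i$ coordinates of $\nu(\eta)$. Then $\nu(\eta)=\nu(\eta_a)\in\nu(B(L))$. This shows that $\Gamma^i(L)\subset\Box_N$. If instead $\nu(\eta)\in\Box_N$, then every exponent of $\eta_a$ is larger than $\nu(\eta)$. Subtracting $\eta_a$ shrinks $T$ and does not change $\nu(\eta)$. After finitely many such steps $\eta$ lies in $Z_N$, and it lies in $B_N$ if it began in $B$. This proves (ii).

For (iii), let $a\in[1,N]^i$. By (F2) there is a map $L+aA\to eH$ that is an isomorphism at $y$, with $e$ at most a constant times $N$. The valuation vectors of sections of $eH|_{Y_i}$ lie in $e$ times the Okounkov body of $H|_{Y_i}$, which is compact \cite{LM}. \done

\begin{proposition}\label{count}
For $0\leq i\leq n$, the set $\Gamma^i(L)$ has $h^i(X,L)$ elements, all of norm $O(\|L\|+1)$.
\end{proposition}

\pf For $i<n$, Lemma \ref{truncation} gives $\Gamma^i(L)=\nu(Z_N)\smallsetminus\nu(B_N)$, and both claims follow. For $i=n$, the sheaf $\omega_X$ is torsion free and is invertible at $y$, and the count is Serre duality. For some $c$ there are maps $\OO(-cH)\to\omega_X\to\OO(cH)$ that are isomorphisms at $y$. Therefore
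\begin{equation}\label{top}
\Gamma^0(-L-cH)\ \subset\ -(1,\ldots,1)-\Gamma^n(L)\ \subset\ \Gamma^0(-L+cH),
\end{equation}
which gives the bound. \done

Finally, we note the effect of multiplying by a section $s\in H^0(X,M)$ with valuation vector $w$:
\begin{equation}\label{product}
u\in\nu(V(L))\ \mbox{ and }\ u+w\in I_i\quad\Longrightarrow\quad u+w\in\nu(V(L+M)).
\end{equation}

\section{Okounkov regions and the volume formula}

We return to characteristic zero. Fix $i<n$, and let $V$ be $Z$ or, if $i>0$, $B$. For $u\in I_i$, define the \emph{threshold}
\[
f_V(L,u)=\min\{l\in\Z:\ u\in\nu(V(L+lH))\}.
\]
This set of integers is nonempty, because $L+aA+lH$ separates jets of any given order at $y$ for $l\gg0$. It is bounded below, because $\dim Y_i>0$ and so $(L+aA+lH)|_{Y_i}$ has no sections for $l\ll0$. By (\ref{product}) it contains every $l\geq f_V(L,u)$. Thus
\begin{equation}\label{between}
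\Gamma^i(L)=\{u\in I_i:\ f_Z(L,u)\leq0<f_B(L,u)\},
\end{equation}
where $f_B=+\infty$ if $i=0$. The main step is to show that the thresholds are asymptotic to homogeneous functions.

Let $\partial_j=\partial/\partial t_j$ and $\theta_j=t_j\partial_j$, viewed as derivations of $k(X)$. If $D$ is a Cartier divisor whose support misses $y$, we trivialize $\OO(D)\subset k(X)$ at $y$ by the function $1$.

\begin{lemma}\label{operators}
There are a group $\Lambda$ of Cartier divisors whose supports miss $y$, containing $H$ and representing every integral numerical class, and an effective $E\in\Lambda$ with $E\sim eH$ for some $e>0$, such that for all $D\in\Lambda$ and $a\in\Z^i$:
\begin{enumerate}
\item[(i)] $t_j$ and $\partial_j$ map $\OO(D)$ into $\OO(D+E)$;
\item[(ii)] $\theta_j$ maps $\OO(D+aA)$ into $\OO(D+aA+E)$;
\item[(iii)] the normalization of $\OO_X$ is contained in $\OO(E)$.
\end{enumerate}
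\end{lemma}

\pf Choose finitely many divisors missing $y$, including $H$, that generate the lattice of numerical classes. Choose a member $E_0$ of a multiple of $|H|$ that misses $y$, such that on $U=X\smallsetminus E_0$ these divisors are zero, the $t_j$ are \'etale coordinates, and $A_j=\mathrm{div}\,t_j$. Let $\Lambda$ be generated by the chosen divisors and $E_0$.

Cover $X$ by finitely many affine open sets $W$ on which the generators of $\Lambda$ and the $A_l$ have equations. On each $W$ consider the following finitely many functions:
\begin{itemize}
\item $t_j$, $\partial_jx$, and $\theta_jx$, for $x$ in a set of algebra generators of $\OO(W)$;
\item $\partial_jg/g$ and $\theta_jg/g$, for $g$ the equation of a generator of $\Lambda$;
\item $\theta_jg/g$, for $g$ the equation of an $A_l$;
\item module generators of the normalization of $\OO(W)$.
\end{itemize}
All are regular on $W\cap U$, so all lie in $\OO(E)$ for some multiple $E$ of $E_0$. The lemma follows from the Leibniz rule, since logarithmic derivatives are additive in the divisor. \done

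It follows that $t_j$ and $\partial_j$ map $V(D)$ to $V(D+E)$, and that $\theta_j$ maps $V_N(D)$ to $V_N(D+E)$. They act on expansions term by term, with monomials outside $I_i$ discarded. We write $|u|=\sum|u_j|$.

\begin{lemma}\label{lipschitz}
There is a constant $C_1$ such that
\[
|f_V(L,u)-f_V(L',u')|\leq C_1\big(\|L-L'\|+|u-u'|+1\big).
\]
\end{lemma}

\pf For $u=u'$ this follows from (F2) and (\ref{product}). So we may assume that $L=L'=D\in\Lambda$. It suffices to show that $f_V(D,\cdot)$ changes by at most $e$ between neighboring points $u,u'$ of $I_i$. Say they differ in the $j$-th coordinate, and let $\nu(\eta)=u$. If $u'_j=u_j+1$, then $\nu(t_j\eta)=u'$. If $u'_j=u_j-1$, then $u_j\neq0$ and $\nu(\partial_j\eta)=u'$. \done

The Euler operators $\theta_j$ allow us to replace the lexicographic order on points by the lexicographic order on large cubes. Let $Q\subset I_i$ be the set of lattice points in $\prod[q_j,q_j+M)$, where $q\in\Z^n$. Say that $v$ \emph{precedes} $Q$ if, for some $j$, we have $v_j<q_j$ and $q_l\leq v_l<q_l+M$ for all $l<j$. For $u\in Q$, put
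\[
\Theta_u=\prod_{j=1}^n\ \prod_{\substack{q_j\leq b<q_j+M\\ b\neq u_j}}(\theta_j-b).
\]
For $D\in\Lambda$, this operator maps $V_N(D)$ to $V_N(D+nME)$.

\begin{lemma}\label{isolate}
Suppose that $u\in Q$ is an exponent of $\eta\in Z(D)$, where $D\in\Lambda$. Then $u$ is the only exponent of $\Theta_u\eta$ in $Q$. Furthermore:
\begin{enumerate}
\item[(i)] if $\nu(\eta)=u$, then no exponent of $\Theta_u\eta$ precedes $Q$;
\item[(ii)] $\nu(\Theta_u\eta)$ is either $u$ or an exponent of $\eta$ that precedes $Q$.
\end{enumerate}
\end{lemma}

\pf The operator $\Theta_u$ multiplies each monomial by a scalar. Since the characteristic is zero, the exponents of $\Theta_u\eta$ are those exponents $v$ of $\eta$ for which each $v_j$ either equals $u_j$ or lies outside $[q_j,q_j+M)$. Such a $v$ lies in $Q$ exactly when $v=u$. It precedes $Q$ exactly when it is lexicographically smaller than $u$. \done

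We also need an inequality that is proved in the appendix. Let $\fa\subset\OO_X$ be an ideal sheaf that is trivial away from $y$ and is generated at $y$ by monomials in the $t_j$. Let $\fa^{[m]}$ be the ideal obtained by raising these monomials to the $m$-th power. Let $\fb^{[m]}$ be either zero for all $m$, or $\sum_{j\leq i}\OO(-mNA_j)$ for a fixed $N>0$. Assume that $\fb^{[1]}\subset\fa$.

\begin{proposition}\label{frobenius}
Let $G$ be a Cartier divisor, and put
\[
h(m,l)=h^0\big(X,(\fa^{[m]}/\fb^{[m]})(mG+lH)\big),\qquad c_0=(2n+1)e.
\]
For each $m\geq1$ and $l\in\Z$, we have $h(mp,lp)\leq p^n\,h(m,l+c_0)$ for all sufficiently large primes $p$.
\end{proposition}

\begin{proposition}\label{convergence}
There is a Lipschitz function $\phi_V$ on $\NR\times\overline{O}_i$, positively homogeneous of degree one, such that
\[
f_V(L,u)=\phi_V([L],u)+o(\|L\|+|u|)\quad\mbox{as }\|L\|+|u|\to\infty.
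\]
\end{proposition}

\pf Write $f=f_V$. It suffices to show that $f(MD,Mw)/M$ converges as $M\to\infty$, for each $D\in\Lambda$ and $w\in O_i\cap\Z^n$. Indeed, by Lemma \ref{lipschitz} the limit is then a homogeneous Lipschitz function of $([D],w)$, so it extends to real points. The same lemma and compactness of the unit ball make the error uniform.

Suppose that this sequence, which is bounded, does not converge. Replacing $(D,w)$ by $(rD+sH,rw)$ multiplies its upper and lower limits by $r$ and subtracts $s$. So we may assume that the lower limit is less than $-K$ and the upper limit is greater than $K$, where $K=C_1(n+1)+ne+1$. The ratio of consecutive primes tends to $1$. By Lemma \ref{lipschitz}, for any fixed $m$ the upper and lower limits are therefore unchanged if $M$ runs only through the numbers $mp$ with $p$ prime. Let $Q_M\subset I_i$ be the set of lattice points in $Mw+[0,M)^n$. Using Lemma \ref{lipschitz} again, we see that for every $m$, each of the following holds with $M=mp$ for infinitely many primes $p$:
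\begin{align}
f(MD,u)&\leq-neM&&\mbox{for all }u\in Q_M,\label{low}\\
f(MD,u)&>(ne+1)M&&\mbox{for all }u\in Q_M.\label{high}
\end{align}

\emph{Step 1: a rank that distinguishes the two cases.} By Lemma \ref{truncation}, choose integers $N,N'>|w|$ with the following property. For all $M\geq1$ and $|l|\leq(ne+1)M$, that lemma applies to $MD+lH$ with pole order $MN$, and $\nu(Z_{MN}(MD+lH))$ lies in the finite box
\[
J_M=\{v\in I_i:\ -MN\leq v_j<MN'\mbox{ for all }j\}.
\]
Note that $Q_M\subset J_M$. Let $R_M$ be the set of points of $J_M$ that precede $Q_M$. For $0\leq l\leq M$, consider the space of $\eta\in V_{MN}(MD+lH)$ with no exponent in $R_M$. Let $\rho(M,l)$ be the rank of the map from this space to $k^{Q_M}$ given by the coefficients in $Q_M$.

Suppose (\ref{low}) holds. By Lemma \ref{truncation}(ii), each $u\in Q_M$ is $\nu(\eta)$ for some $\eta\in V_{MN}(MD+lH-nME)$. By Lemma \ref{isolate}(i), $\Theta_u\eta$ lies in the space just defined, and its only exponent in $Q_M$ is $u$. Hence $\rho(M,l)=M^n$.

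Suppose (\ref{high}) holds, and that some $\eta$ in this space has an exponent $u\in Q_M$. Then $\Theta_u\eta$ is a nonzero element of $V_{MN}(MD+lH+nME)$, so $\nu(\Theta_u\eta)\in J_M$. Since $\eta$ has no exponent in $R_M$, Lemma \ref{isolate}(ii) gives $\nu(\Theta_u\eta)=u$. So $f(MD,u)\leq l+neM$, contrary to (\ref{high}). Hence $\rho(M,l)=0$.

\emph{Step 2: the rank as a difference of dimensions.} Translate $R_1$ and $R_1\cup\{w\}$ by $N$ in each of the first $i$ coordinates. The results are finite, downward closed subsets of $\Z^n_{\geq0}$. They index the monomials outside two monomial ideals $\fa_1\supset\fa_2$, both of which contain $t_1^N,\ldots,t_i^N$. A point $v$ lies in $R_M$ exactly when $\lfloor v/M\rfloor\in R_1$, and in $Q_M$ exactly when $\lfloor v/M\rfloor=w$. So the monomials outside $\fa_1^{[M]}$ and $\fa_2^{[M]}$ correspond in the same way to $R_M$ and $R_M\cup Q_M$.

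Let $h_1$ and $h_2$ be the functions of Proposition \ref{frobenius} for these two ideals, with $G=D+NS$. Here we take $\fb^{[M]}=\sum_{j\leq i}\OO(-MNA_j)$ if $V=Z$, and $\fb^{[M]}=0$ if $V=B$. In both cases the sections of $(\OO/\fb^{[M]})(MG+lH)$ map onto $V_{MN}(MD+lH)$. The numbers $h_1(M,l)$ and $h_2(M,l)$ are the dimensions of the spaces of sections whose polar parts have no exponent in $R_M$ and in $R_M\cup Q_M$, respectively. Therefore
\[
\rho(M,l)=h_1(M,l)-h_2(M,l).
\]

\emph{Step 3: comparison along primes.} Each $h_s(M,l)$ is nondecreasing in $l$, and is $O(M^n)$ for $l\leq M$. So
\[
\sigma(\tau)=\liminf_M\ M^{-n}(h_1+h_2)(M,\lfloor\tau M\rfloor)
\]
is bounded and nondecreasing on $[0,1]$. Choose $\tau_1<\tau_2$ in $[0,1]$ with $\sigma(\tau_2)<\sigma(\tau_1)+\frac14$. Then choose $m$ such that $l=\lceil\tau_1m\rceil$ satisfies $l+c_0\leq\lfloor\tau_2m\rfloor$, and such that the numbers $b_s=m^{-n}h_s(m,\lfloor\tau_2m\rfloor)$ satisfy
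\[
b_1+b_2<\sigma(\tau_1)+\tfrac14.
\]
Put $x_s(p)=(mp)^{-n}h_s(mp,lp)$. For all large primes $p$, Proposition \ref{frobenius} gives $x_s(p)\leq b_s$. Since $lp\geq\tau_1mp$, we also have $x_1(p)+x_2(p)>\sigma(\tau_1)-\frac14$ for large $p$. The two numbers $b_s-x_s(p)$ are thus nonnegative, with sum less than $\frac12$. It follows that
\[
\left|\frac{\rho(mp,lp)}{(mp)^n}-(b_1-b_2)\right|<\frac12
\]
for all large $p$. But by Step 1 the quotient $\rho(mp,lp)/(mp)^n$ takes each of the values $0$ and $1$ infinitely often. This is a contradiction. \done

From the definition of $f_V$ and from (\ref{product}), we obtain
\begin{equation}\label{monotone}
\phi_V(\xi+tH,u)=\phi_V(\xi,u)-t,\qquad \phi_V(\xi+A,u)<\phi_V(\xi,u)\ \mbox{ for $A$ ample}.
\end{equation}
For the second statement, global generation gives the weak inequality for every ample class, and one applies it to $A-\epsilon H$. We next show that the zero sets of $\phi_V$ are thin over every class.

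\begin{lemma}\label{thin}
For each $R$ there is a constant $c$ such that, if $\|\xi\|\leq R$ and $0<\epsilon\leq1$, then
\[
\vol\{u\in O_i:\ |u|<R,\ |\phi_V(\xi,u)|<\epsilon\}\leq c\,\epsilon.
\]
\end{lemma}

\pf Suppose that Lemma \ref{truncation} applies to $L$ and $L+H$ with pole order $N$. We claim that
\begin{equation}\label{step}
\dim V_N(L+H)-\dim V_N(L)=O(N^{n-1}).
\end{equation}
By (\ref{graded}), the cokernel of $\cP_N(L)\to\cP_N(L+H)$ is filtered by $N^i$ line bundles on $Y_i\cap H$. By (F3), each has $O(N^{n-i-1})$ independent sections. This proves the claim for $Z$. The claim for $B$ follows from Lemma \ref{truncation}(i), since (F3) for $\OO_H$ gives $h^i(L+H)-h^i(L)=O(N^{n-1})$.

Now choose $L_m$ with $[L_m]/m\to\xi$, and put $l=\lceil2\epsilon m\rceil$ and $N=c'm$, where the integer $c'$ is large in terms of $R$. Let $m$ be large. By Proposition \ref{convergence} and Lemma \ref{truncation}(ii), every lattice point in the $m$-fold dilation of the open set in the statement lies in $\nu(V_N(L_m+lH))\smallsetminus\nu(V_N(L_m-lH))$. By (\ref{step}), there are $O(\epsilon m^n)$ such points. \done

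\noindent\emph{Proof of Theorem \ref{shape}:} For $i<n$, set $\alpha_i=\phi_Z$ and $\beta_i=\phi_B$, with $\beta_0=+\infty$. Since $B\subset Z$, we have $\alpha_i\leq\beta_i$. If $x\in\NR\times O_i$ and $\alpha_i(x)<0<\beta_i(x)$, then $x\in\Delta^i$ by (\ref{between}) and Proposition \ref{convergence}. Conversely, let $x\in\Delta^i$, and let $U$ be an open neighborhood as in Definition \ref{region}. Then $U\subset\NR\times O_i$, and $\alpha_i\leq0\leq\beta_i$ on $U$. Moving $x$ in the directions $\pm H$ and using (\ref{monotone}), we see that both inequalities are strict at $x$. The equality $\Delta^n=-\Delta^0$ follows from (\ref{top}).

Passing to the limit in (\ref{product}) gives
\[
\phi_V(x+x')\leq\phi_V(x)+\alpha_0(x')
\]
whenever $x$ and $x+x'$ lie in $\NR\times O_i$ and $x'\in\NR\times O_0$. For $i=0$ this shows that $\Delta^0$ is a convex cone. Now take $x,x',x''$ as in the last assertion, with $i<n$. Then $x+x'\in\NR\times O_i$, and
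\[
\alpha_i(x+x')\leq\alpha_i(x)<0<\beta_i(x+x'+x'')\leq\beta_i(x+x').
\]
For $i=n$ the assertion follows from convexity of $\Delta^0$.

Finally, let $D$ be big. Its Okounkov body is the closure of $\bigcup_m\frac1m\Gamma^0(mD)$. It contains $\Delta^0(D)$ and is contained in $\{\alpha_0(D,\cdot)\leq0\}$, because $u\in\Gamma^0(mD)$ implies $ru\in\Gamma^0(rmD)$ for all $r\geq1$. By Lemma \ref{thin}, the open convex set $\Delta^0(D)$ has full measure in this convex body, and hence is its interior. \done

\noindent\emph{Proof of Theorem \ref{main}:} By (\ref{top}) we may assume that $i<n$. The set $\Delta^i(\xi)$ is open by definition. Proposition \ref{count} shows that it and the sets $\frac1m\Gamma^i(L_m)$ lie in a fixed closed ball. Let $\mathcal{W}$ be the part of this ball that lies in $\partial O_i$ or in the zero set of $\alpha_i(\xi,\cdot)$ or $\beta_i(\xi,\cdot)$. It is compact, it contains the boundary of $\Delta^i(\xi)$, and by Lemma \ref{thin} it has measure zero.

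Fix an open neighborhood $U$ of $\mathcal{W}$. On the part of the ball in $\overline{O}_i\smallsetminus U$, both functions are bounded away from zero. By (\ref{between}) and Proposition \ref{convergence}, the sets $\Gamma^i(L_m)$ and $m\Delta^i(\xi)\cap\Z^n$ therefore agree outside $mU$ for $m\gg0$. We can take $U$ to be a finite union of cubes of arbitrarily small total volume, so the two sets differ in $o(m^n)$ points.

Proposition \ref{count} now gives $n!\,h^i(L_m)/m^n\to\vol\Delta^i(\xi)$. By Theorem \ref{shape} and Lemma \ref{thin}, this volume is homogeneous and locally Lipschitz in $\xi$. It agrees with $\h^i$ on integral classes, and hence everywhere. \done

\section{Higher restricted volumes}

In this section $X$ and the $Y_j$ are smooth. The ranks $r^q_j(mL)$ grow at most like $m^{n-j}$, so the count in Theorem \ref{main} does not detect them. The thresholds do, since Proposition \ref{convergence} holds up to the boundary of the orthant.

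\begin{lemma}\label{slice}
For $0<j<n$ and $0\leq q\leq n-j$,
\[
r^q_j(L)=\#\{u\in\Gamma^{n-q}(K_X-L):\ u_1=\cdots=u_j=-1\}.
\]
\end{lemma}

\pf For $q=0$, this says that $r^0_j(L)$ is the number of points of $\Gamma^0(L)$ whose first $j$ coordinates vanish, which is clear. Let $q>0$, and put $i=n-q$ and $M=K_X-L$, so that $j\leq i<n$. By Serre duality, $r^q_j(L)$ is the rank of
\begin{equation}\label{gysin}
\mathrm{Ext}^i(\OO_{Y_j},M)\to H^i(X,M).
\end{equation}
The only nonzero local cohomology sheaf of $M$ along $Y_i$ is $\cP(M)$, in degree $i$. So $Z(M)=H^i_{Y_i}(X,M)$, and the map $Z(M)\to H^i(X,M)$ of Lemma \ref{truncation} is, up to sign, the map that forgets supports. Likewise, the sequence for $\mathrm{Ext}$ with supports in $Y_i$ reads
\[
\mathrm{Hom}(\OO_{Y_j},\cP(M))\to\mathrm{Ext}^i(\OO_{Y_j},M)\to H^{i-j}(Y_j\smallsetminus Y_i,\ M+A_1+\cdots+A_j).
\]
The last group vanishes, because $Y_j\smallsetminus Y_i$ is covered by $i-j$ affine open sets. Hence the image of (\ref{gysin}) is the image of the space $W\subset Z(M)$ of polar parts killed by the ideal of $Y_j$.

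A nonzero $\eta$ lies in $W$ exactly when all of its exponents satisfy $u_1=\cdots=u_j=-1$. Since these coordinates are always at most $-1$, this happens exactly when $\nu(\eta)$ satisfies the same equations. For large $N$, the image of $W$ is $(W\cap Z_N)/(W\cap B_N)$, and the lemma follows by counting leading exponents. \done

\noindent\emph{Proof of Theorem \ref{restricted}:} Let $\Pi_j=\{u_1=\cdots=u_j=0\}$. Let $\Sigma$ be the set of $\xi$ such that, for some $i<n$ and $0<j<n$, one of the functions $\alpha_i(\pm\xi,\cdot)$, $\beta_i(\pm\xi,\cdot)$ vanishes on a set of positive measure in $\overline{O}_i\cap\Pi_j$. By (\ref{monotone}), as $\xi$ moves along a line of ample direction, the zero sets of any one of these functions are pairwise disjoint. So the line meets $\Sigma$ in a countable set.

Let $\xi\notin\Sigma$ and $q>0$, and put $i=n-q$. The set $\overline{\Delta^i(-\xi)}\cap\Pi_j$ lies between the subsets of $\overline{O}_i\cap\Pi_j$ defined over $-\xi$ by $\alpha_i<0<\beta_i$ and by $\alpha_i\leq0\leq\beta_i$. These differ by a set of measure zero in $\Pi_j$. We can therefore count the points in Lemma \ref{slice} exactly as in the proof of Theorem \ref{main}, working in $\Pi_j$ in place of $\R^n$. This gives the first assertion. For $q=0$, count the points of $\Gamma^0(L_m)\cap\Pi_j$ in the same way, and use $\Delta^n=-\Delta^0$.

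The map $H^q(X,L-A_1)\to H^q(X,L)$ has cokernel of dimension $r^q_1(L)$. By Serre duality, its kernel has dimension $r^{n-q}_1(K_X-L+A_1)$. So
\begin{equation}\label{difference}
h^q(L)-h^q(L-A_1)=r^q_1(L)-r^{n-q}_1(K_X-L+A_1).
\end{equation}
The first assertion holds for every sequence tending to $\pm\xi$. Hence, given $\delta>0$, there is a neighborhood of $\xi$ such that, if $m$ is large and $[L]/m$ is in this neighborhood, the right side of (\ref{difference}) is within $\delta m^{n-1}$ of
\[
\frac{m^{n-1}}{(n-1)!}\left(\mathrm{vol}^q_{X|Y_1}(\xi)-\mathrm{vol}^{n-q}_{X|Y_1}(-\xi)\right).
\]
For small $t$ of either sign, sum (\ref{difference}) over the steps from $L_m$ to $L_m+\lfloor tm\rfloor A_1$, and apply Theorem \ref{main} at both ends. Letting $t$ and then $\delta$ tend to zero gives the derivative. \done

\section{Examples}

On $\PP^n$ with a flag of coordinate subspaces, $\Delta^0(\OO(1))$ is the open standard simplex and $\Delta^n(\OO(-1))$ is its negative, in agreement with \cite{HKP}. On other toric varieties the invariant flags are usually not ample. Our regions then give the same numbers as the toric ones, but their shapes can be different.

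\medskip\noindent\textbf{Surfaces.} Let $X$ be a smooth surface, $C=A_1$ a smooth curve, and $y$ a general point of $C$. Suppose that $L\cdot C>0$. For $s>0$, let $P_s$ be the positive part in the Zariski decomposition of $L+sC$, or zero if this class is not pseudoeffective. Then, up to a set of measure zero,
\[
\Delta^1(L)=\{(-s,w):\ s>0,\ \ P_s\cdot C<w<(L+sC)\cdot C\}.
\]
Indeed, for $m\gg0$ and $a\geq1$ the bundles $(mL+aC)|_C$ are nonspecial, so each of their nonzero sections is the leading coefficient of an element of $Z(mL)$. On the other hand, for $N\geq a$ we have $(-a,w)\in\nu(B(mL))$ exactly when $(N-a,w)\in\Gamma^0(mL+NC)$. The formula now follows from the description of Okounkov bodies of surfaces in \cite[Theorem 6.4]{LM}.

For $\OO(a,-b)$ on $\PP^1\times\PP^1$, with $a>b>0$ and $C$ the diagonal, this is a trapezoid of Euclidean area $ab$, while the toric region is a rectangle. Next let $X$ be the blowup of $\PP^2$ at two points, with $C$ anticanonical. Let $L=\ell+E_1+2E_2$, where $\ell$ is the class of a line and the $E_j$ are the exceptional curves. Then $\Delta^1(L)$ is the nonconvex quadrilateral
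\[
0<s<2,\qquad 4+8s-\max(1-s,0)<w<6+7s,
\]
whose volume is $\h^1(L)=5$.

\medskip\noindent\textbf{The exceptional set.} On $\PP^1\times\PP^1$ with $Y_1$ the diagonal, we have $r^1_1(\OO(-m,0))=m-1$ and $r^1_1(\OO(-m,-1))=0$. So the class of $\OO(-1,0)$ must be excluded in Theorem \ref{restricted}.

\medskip\noindent\textbf{Positive characteristic.} Let $X=\PP^1\times\PP^1$ in characteristic $2$, with $C$ the diagonal and $L=\OO(1,-5)$. Then $h^1(mL)/m^2\to5$. The number of points of $\Gamma^1(mL)$ with $u_1\geq-3m$ is
\[
\kappa_m=h^0\big(\OO_{3mC}(4m,-2m)\big).
\]
Let $q$ be a power of $2$. The pushforward of $\OO_X$ under the $q$-th power Frobenius is a sum of $q^2$ line bundles, each of bidegree in $\{0,-1\}^2$, and all but $2q-1$ of them are $\OO(-1,-1)$. The space $H^0(\OO_{3C}(3,-3))$ is the kernel of the map $H^1(\OO(0,-6))\to H^1(\OO(3,-3))$ given by the cube of the equation of $C$. This kernel is zero, because all the coefficients $\binom{3}{j}$ are odd. Hence $\kappa_q=O(q)$.

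On the other hand, $\OO(1,-1)$ is trivial on $C$, so $\OO(q,-q)$ is trivial on $qC$. For $m=\lfloor q/3\rfloor$ this gives $\kappa_m\geq h^0(X,\OO(4m-q,q-2m))\sim m^2$. Thus the sets $\frac1m\Gamma^1(mL)$ do not equidistribute in any region, although their normalized cardinalities converge.

\section{Appendix: Reduction modulo primes}

We prove Proposition \ref{frobenius}. Write $\cG_m=\fa^{[m]}/\fb^{[m]}$.

Choose a finitely generated subring $R\subset k$ over which $X$, its normalization, the flag, the $t_j$, and the divisors $G$, $H$, and $E$ are defined. After enlarging $R$ we may assume the following.
\begin{itemize}
\item The models of $X$ and the $Y_j$ are flat and projective, with geometrically integral fibers.
\item The model of the normalization restricts to the normalization of each geometric fiber.
\item The $t_j$ are \'etale coordinates along the section $y$, and $t_j$ is an equation of $A_j$ there for $j<n$.
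\item The relation $E\sim eH$ holds over $R$, as do the finitely many memberships used in the proof of Lemma \ref{operators}.
\end{itemize}
In particular, parts (i) and (iii) of Lemma \ref{operators} hold on every geometric fiber, with the same $e$.

For every $m$, the model of $\OO/\fa^{[m]}$ is free over $R$, with a basis of monomials. The model of $\OO/\fb^{[m]}$ is flat, since $\fb^{[m]}$ is zero or is generated by a sequence that is regular on each fiber. So all the sheaves
\[
\cG_m=\ker\big(\OO/\fb^{[m]}\to\OO/\fa^{[m]}\big)
\]
have flat models whose formation commutes with base change. For a closed point $s\in\mathrm{Spec}\,R$, let $X_s$ be the geometric fiber, and let $h_s(m,l)$ be the analogue of $h(m,l)$ on $X_s$.

\begin{lemma}\label{charp}
If $s$ has characteristic $p$, then $h_s(mp,lp)\leq p^n\,h_s(m,l+c_0)$.
\end{lemma}

\pf We work on $X_s$, with absolute Frobenius $F$. Each rational function can be written uniquely as $g=\sum_\gamma g_\gamma^p\,t^\gamma$, where $\gamma$ runs over $\{0,\ldots,p-1\}^n$. By Wilson's theorem,
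\[
g_\gamma^p=(-1)^n\,\partial_1^{p-1}\cdots\partial_n^{p-1}\big(t_1^{p-1-\gamma_1}\cdots t_n^{p-1-\gamma_n}\,g\big).
\]
The right side involves fewer than $2np$ of the operators $t_j$ and $\partial_j$. So, if $g$ is a local section of $\OO$, Lemma \ref{operators}(i) shows that $g_\gamma^p$ lies in $\OO(2npE)$. By Lemma \ref{operators}(iii), $g_\gamma$ then lies in $\OO((2n+1)E)\cong\OO(c_0H)$. Thus $g\mapsto(g_\gamma)$ is an $\OO$-linear map
\[
\psi:F_*\OO\to\OO(c_0H)^{\oplus p^n}.
\]
It is an isomorphism at $y$, where the $t_j$ are \'etale coordinates.

We have $F_*(\OO/\fa^{[mp]})=F_*\OO\otimes\OO/\fa^{[m]}$, and similarly for $\fb$. Tensoring $\psi$ with $\OO/\fb^{[m]}\to\OO/\fa^{[m]}$ and taking kernels gives a map
\[
F_*\cG_{mp}\to\cG_m(c_0H)^{\oplus p^n},
\]
which is again an isomorphism at $y$. Twist it by $mG+lH$ and use the projection formula. The resulting map
\[
H^0\big(\cG_{mp}(mpG+lpH)\big)\to H^0\big(\cG_m(mG+(l+c_0)H)\big)^{\oplus p^n}
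\]
is injective. Indeed, $\OO/\fb^{[mp]}$ is filtered by line bundles on the fiber of $X$ or of $Y_i$, which is integral, so a section on the left is determined by its germ at $y$. The ground field is perfect, so pushing forward by $F$ does not change dimensions. \done

\noindent\emph{Proof of Proposition \ref{frobenius}:} Fix $m$ and $l$. We have $h_s(m,l+c_0)=h(m,l+c_0)$ for $s$ in a dense open subset of $\mathrm{Spec}\,R$. This subset contains closed points of every sufficiently large characteristic $p$. At such a point, semicontinuity and Lemma \ref{charp} give
\[
h(mp,lp)\leq h_s(mp,lp)\leq p^n\,h_s(m,l+c_0)=p^n\,h(m,l+c_0),
\]
as required. \done

\end{document}
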